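\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Tree packings in graphs of given minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gerbner, Keszegh and Palmer conjectured that any trees $T_1,\dots,T_k$ with $|T_i|=i$ pack into every graph of minimum degree at least $k-1$. This strengthens the tree packing conjecture of Gy\'arf\'as. We prove their conjecture asymptotically: minimum degree $(1+o(1))k$ suffices, with no restriction on the order of the host graph or on the degrees of the trees.

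We deduce this from a packing theorem for $n$-vertex graphs of minimum degree at least $(\frac12+o(1))n$, which gives approximate decompositions when the host graph is regular.
\end{abstract}

\maketitle

\section{Introduction}

A graph of minimum degree $k-1$ contains every tree on $k$ vertices, as one sees by embedding one vertex at a time. It is much harder to say how many trees such a graph must contain simultaneously. A collection of graphs \emph{packs} into $G$ if its members have pairwise edge-disjoint copies in $G$. The smallest graph of minimum degree $k-1$ is $K_k$, and the tree packing conjecture of Gy\'arf\'as from 1976 (see \cite{GL}) asserts that any trees $T_1,\dots,T_k$ with $|T_i|=i$ pack into it.

Gy\'arf\'as and Lehel \cite{GL} verified this when every tree is a star or a path, and Zaks and Liu \cite{ZL} found a second proof. Bollob\'as \cite{B} packed the smallest $\lfloor k/\sqrt2\rfloor$ trees. For trees of bounded degree, B\"ottcher, Hladk\'y, Piguet and Taraz \cite{BHPT} proved an asymptotic version, and Joos, Kim, K\"uhn and Osthus \cite{JKKO} proved the exact statement for large $k$. Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz \cite{ABCHPT} allowed degrees up to $ck/\log k$. Janzer and Montgomery \cite{JM} packed the largest $\Omega(k)$ trees with no degree restriction. The preprint \cite{CCG} announces a proof of the whole conjecture; we do not use it.

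Less is known when the host graph is neither complete nor quasirandom. Condon, Kim, K\"uhn and Osthus \cite{CKKO} showed that almost regular $n$-vertex graphs of degree at least $(\frac12+o(1))n$ can be approximately decomposed into bounded degree trees. Kim, Kim and Liu \cite{KKL} reached every linear degree, for almost spanning trees and hosts without large bipartite holes. Both results need an almost regular host and trees of bounded degree. The following conjecture makes neither assumption.

\begin{conjecture}[Gerbner, Keszegh and Palmer \cite{GKP}]\label{conj}
If $\delta(G)\ge k-1$, then any trees $T_1,\dots,T_k$ with $|T_i|=i$ pack into $G$.
\end{conjecture}

It is shown in \cite{GKP} that this holds when $|G|$ is large in terms of $k$. The paper \cite{GKP} also poses a version for $k$-chromatic hosts, which Gy\'arf\'as \cite{Gy} reduced to the tree packing conjecture. We know of no such reduction for Conjecture~\ref{conj}. The Erd\H{o}s--S\'os conjecture was proved in 2026 (see \cite{RS,W}), so one can now run the greedy argument of Bollob\'as \cite{B} with it. This settles the case $|G|\ge2k$. For hosts of arbitrary order it shows that minimum degree $(2/\sqrt3+o(1))k$ suffices, which is the best previous general bound known to us. Our main theorem gives the optimal constant.

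\begin{theorem}\label{thm:main}
For every $\eps>0$ there exists $k_0$ such that the following holds for all $k\ge k_0$. If $G$ is a graph with $\delta(G)\ge(1+\eps)k$, then any trees $T_1,\dots,T_k$ with $|T_i|=i$ pack into $G$.
\end{theorem}

Since $T_k$ may be a star, $1+\eps$ cannot be replaced by a constant smaller than $1$. We do not prove the exact form of Conjecture~\ref{conj}. Theorem~\ref{thm:main} follows from the next result, which packs more trees when the host has more vertices.

\begin{theorem}\label{thm:dense}
For every $\eps>0$ there exists $n_0$ such that the following holds for all $n\ge n_0$. Let $G$ be an $n$-vertex graph with $\delta(G)\ge d\ge(\frac12+\eps)n$, and let $m\le(1-\eps)n$. Then any trees $T_1,\dots,T_m$ with $e(T_i)\le id/n$ pack into $G$.
\end{theorem}

If $G$ is $d$-regular and the trees are as large and as numerous as allowed, they cover all but a proportion $2\eps+o(1)$ of the edges. So Theorem~\ref{thm:dense} is asymptotically sharp for every regular host.

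Our starting point is the key idea of Kim, Kim and Liu \cite{KKL}. They cut each tree into a small connecting part and many small subtrees, and pack the connecting parts first, using no host vertex too often. The subtrees are then laid on a matching of clusters, each in a random orientation. In this way a disconnected structure can carry a tree with any bipartition. We use a fractional matching of clusters for each class of trees. It comes from a continuous form of the Zaks--Liu construction \cite{ZL}, in which matchings take the place of paths. This leaves exactly enough room for the edges at vertices of large degree.

Two further ingredients are needed. To transfer this plan to an arbitrary, irregular host, we choose the clusters at random and embed by random walks. (Random walks and random homomorphisms were used to allocate trees in \cite{KMO,BHPT}.) To round the resulting fractional packing, we must deal with the large codegrees caused by vertices of large degree. We confine these to small cells and treat each cell exactly, in the spirit of Kahn and Kayll \cite{KK}.

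Gerbner, Keszegh and Palmer \cite{GKP} also conjectured that average degree $k-1$ suffices. Our proof uses the minimum degree in an essential way, and leaves the following open.

\begin{question}
Does Theorem~\ref{thm:main} hold with average degree in place of minimum degree?
\end{question}

\section{Preliminaries}

We write $[t]=\{1,\dots,t\}$, and $d_G(v,U)$ for the number of neighbours of $v$ in $U$. For a function $g$ and a set $X$ we write $g(X)=\sum_{x\in X}g(x)$. Constants in a hierarchy such as $1/n\ll a\ll b$ are chosen from right to left, each sufficiently small in terms of those to its right. We ignore rounding where it does not matter.

We use three standard concentration inequalities. \emph{Hoeffding's inequality} \cite{H} says that if $|V|=n$, $g:V\to[0,1]$ and $B$ is a uniformly random $b$-subset of $V$, then $\PP[|g(B)-\frac bng(V)|\ge t]\le2e^{-2t^2/b}$. \emph{McDiarmid's inequality} \cite{M} says that if $X$ is a function of independent variables, the $i$th of which can change it by at most $c_i$, then $\PP[|X-\EE X|\ge t]\le2\exp(-2t^2/\sum c_i^2)$. The third is a consequence of Freedman's inequality \cite{F}.

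\begin{lemma}\label{lem:free}
Let $X_1,X_2,\dots$ be finitely many random variables in $[0,M]$, revealed in turn. Suppose that their conditional expectations given the past always sum to at most $\mu$. Then for $t>0$ we have $\PP[\sum X_i\ge\mu+t]\le\exp(-t^2/(2M(\mu+t)))$.
\end{lemma}

We also use Ghouila-Houri's theorem \cite{GH}: a digraph on $b$ vertices with all in- and outdegrees at least $b/2$ has a directed Hamilton cycle. The other two results that we quote are the following.

\begin{theorem}[Erd\H{o}s--S\'os theorem, see \cite{RS,W}]\label{thm:ES}
Every $n$-vertex graph with more than $(k-2)n/2$ edges contains every tree on $k$ vertices.
\end{theorem}

\begin{theorem}[Ehard, Glock and Joos \cite{EGJ}]\label{thm:EGJ}
Let $\delta\in(0,1)$, $r\ge2$ and $\xi=\delta/(50r^2)$, and let $\Delta$ be sufficiently large. Let $\cH$ be an $r$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\xi^2})$ edges. Let $\Omega$ be a set of at most $\exp(\Delta^{\xi^2})$ functions $\omega:E(\cH)\to\mathbb R_{\ge0}$, each with $\omega(E(\cH))\ge\Delta^{1+\delta}\max\omega$. Then $\cH$ has a matching $\cM$ with $\omega(\cM)=(1\pm\Delta^{-\xi})\omega(E(\cH))/\Delta$ for all $\omega\in\Omega$.
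\end{theorem}

We need a weighted form of Theorem~\ref{thm:EGJ}.

\begin{corollary}\label{cor:EGJ}
Suppose $1/n\ll\zeta,\alpha,1/r\le1/2$. Let $\cH$ be a hypergraph with at most $n^r$ edges, possibly repeated, each of size between $1$ and $r$. Let $p:E(\cH)\to\mathbb R_{\ge0}$ give total weight at most $1+n^{-\alpha}$ to the edges containing any vertex, and at most $n^{-\alpha}$ to those containing any two vertices. Let $\Omega$ be a set of at most $rn$ functions $\omega:E(\cH)\to[0,r]$ with $\sum_ep(e)\omega(e)\le rn$. Then $\cH$ has a matching $\cM$ with $\omega(\cM)=\sum_ep(e)\omega(e)\pm\zeta n$ for all $\omega\in\Omega$.
\end{corollary}

\begin{proof}
Add $n$ new edges of weight $1$, each consisting of one new vertex. Let $\omega_0$ be their indicator function, and let each $\omega\in\Omega$ vanish on them. Put $D=n^{r+1}$. Replace each edge $e$ by $\lfloor p(e)D\rfloor$ copies, and extend each copy to size $r+1$ with private vertices. Apply Theorem~\ref{thm:EGJ} with $\Delta=(1+n^{-\alpha})D$ and $\delta=\alpha/(2r+4)$ to $\omega_0$ and all the functions $\omega+\omega_0$. This is allowed because $\Delta^\delta\le n^{\alpha/2}$ and each function has total at least $nD$. The floors change each weighted sum by at most $1$, and the other errors are $o(n)$. Now discard the new edges.
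\end{proof}

The next lemma removes a small part of a tree so that three given sets become connected in each remaining component. The removed part will be easy to put back.

\begin{lemma}\label{lem:cut}
Let $T$ be a tree, let $\ell\in\mathbb N$ and let $\emptyset\ne A_1\subseteq A_2\subseteq A_3\subseteq V(T)$. Then there are $Z\subseteq V(T)\setminus A_1$ and $S_1\subseteq S_2\subseteq S_3\subseteq V(T)\setminus Z$ satisfying the following.
\begin{enumerate}[label={\rm(S\arabic*)}]
\item\label{S1} $A_j\setminus Z\subseteq S_j$ and $|S_j|\le(3\ell)^j|A_j|$ for each $j\in[3]$.
\item\label{S2} Each component of $T-Z$ meets $S_3$, and its intersection with each $S_j$ is connected or empty.
\item\label{S3} $|Z|\le3|T|/\ell$, and $Z$ can be ordered so that each of its vertices has at most two neighbours that are earlier or outside $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
First consider a single non-empty set $A$. Let $T_A$ be the smallest subtree containing $A$, and let $A'$ consist of $A$ and the vertices of degree at least three in $T_A$. Then $|A'|\le2|A|$, and $T_A-A'$ consists of at most $2|A|$ paths. For $x$ on one of these paths, let $T_x$ be the component of $T-E(T_A)$ containing $x$.

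On each path with at least $\ell$ vertices choose $x$ with $|T_x|$ minimal, and let $Z$ be the union of the chosen sets $V(T_x)$. Let $S$ consist of $A'$ and the vertices of the other paths. Then $|S|\le2\ell|A|$ and $|Z|\le|T|/\ell$, and each component of $T-Z$ meets $S$ in a non-empty connected set. Order each chosen $T_x$ outwards from $x$. Then $x$ has two neighbours outside $Z$ and no earlier one, and every other vertex of $T_x$ has one earlier neighbour and none outside $Z$.

Apply this to $A_1$ to obtain $Z_1,S_1$. Apply it in each component of $T-Z_1$ to the part of $A_2\cup S_1$ lying there, to obtain $Z_2,S_2$. Apply it in the same way in $T-Z_1-Z_2$ to $A_3\cup S_2$, to obtain $Z_3,S_3$. The lemma holds with $Z=Z_3\cup Z_2\cup Z_1$, listed in this order.
\end{proof}

Our last lemma is the fractional plan. Think of $n_j$ trees with $s_j$ edges each, whose vertices of large degree are placed in a cluster of size $n_j$. A proportion $\theta_j$ of their edges leave these vertices, and the other edges are distributed among pairs of clusters according to $p_j$.

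\begin{lemma}\label{lem:plan}
Let $I_0,\dots,I_r$ partition $[N]$ into non-empty sets, and let $n_j=|I_j|$. Let $\theta_j\in[0,1]$ and $s_j\ge0$ be such that $s_j\le N-t$ for all $t\in I_j$. Then there are symmetric probability distributions $p_0,\dots,p_r$ on $\{0,\dots,r\}^2$, with marginals $\mu_0,\dots,\mu_r$, such that for all $\alpha,\beta\in\{0,\dots,r\}$, not necessarily distinct,
\begin{align}
s_\alpha\mu_\alpha(\beta)&\le n_\beta,\label{T1}\\
n_\alpha\theta_\alpha s_\alpha\mu_\alpha(\beta)+n_\beta\theta_\beta s_\beta\mu_\beta(\alpha)+2\sum_jn_j(1-\theta_j)s_jp_j(\alpha,\beta)&\le n_\alpha n_\beta.\label{T2}
\end{align}
\end{lemma}

\begin{proof}
For $t\in I_j$ write $\theta(t)=\theta_j$ and $s(t)=s_j$. Put
\[
l_t=\tfrac12\sum_{i\le t}\theta(i),\qquad h_t=N-\sum_{i\le t}(1-\theta(i)),\qquad J_t=(l_{t-1},l_t).
\]
Then $h_t-2l_t=N-t$. The intervals $J_t$ and $N-J_t$, for $t\in[N]$, are pairwise disjoint and have length at most $1/2$. So we can partition $[0,N]$ into sets $X_j$ of measure $n_j$ such that $J_t\cup(N-J_t)\subseteq X_j$ for all $t\in I_j$.

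Let $s(t)>0$. Choose $z\in(l_t,h_t-l_t)$, $y\in[0,1-\theta(t)]$ and $c\in[l_{t-1},l_t]$ independently and uniformly, and put
\[
\xi=z+y/2,\qquad \xi'=h_t-z+y/2.
\]
Let $(c_t,\xi_t,\xi_t')$ be $(c,\xi,\xi')$ or $(N-c,N-\xi,N-\xi')$, each with probability $1/2$. The law of $(\xi_t,\xi_t')$ is symmetric, and $\xi_t$ has density at most $1/(N-t)$. If $s_j>0$, let $p_j(\alpha,\beta)$ be the average of $\PP[\xi_t\in X_\alpha,\ \xi'_t\in X_\beta]$ over $t\in I_j$. Otherwise choose $p_j$ arbitrarily. Then \eqref{T1} holds.

Define measures on $[0,N]^2$ as follows. Let $\nu_t$ be $\theta(t)s(t)$ times the law of $(c_t,\xi_t)$, let $\nu_t^\top$ be its transpose, and let $\rho_t$ be $2(1-\theta(t))s(t)$ times the law of $(\xi_t,\xi_t')$. The left side of \eqref{T2} is the mass that $\sum_t(\nu_t+\nu_t^\top+\rho_t)$ gives to $X_\alpha\times X_\beta$. So it suffices to show that this sum has density at most $1$.

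Almost surely,
\[
c\in J_t,\qquad \xi,\xi'>l_t,\qquad c+\xi\le h_{t-1},\qquad h_t\le\xi+\xi'\le h_{t-1}\le N.
\]
Thus the unreflected halves of the measures lie below the antidiagonal of the square and the reflected halves lie above it. By symmetry we need only consider the former. The map $(z,y)\mapsto(\xi,\xi')$ preserves area. Hence the halves of $\nu_t$ and $\rho_t$, when non-zero, have densities at most
\[
\frac{\theta(t)s(t)}2\cdot\frac2{\theta(t)(N-t)}\le1
\qquad\text{and}\qquad
\frac{(1-\theta(t))s(t)}{(1-\theta(t))(N-t)}\le1.
\]
Their supports are disjoint up to null sets. Indeed, the measures $\nu_t$ and $\nu_t^\top$ are separated from each other by the smaller coordinate and its position. The $\rho_t$ are separated from each other by the coordinate sum. Finally, $\nu_t$ and $\nu_t^\top$ are separated from $\rho_i$ by the smaller coordinate if $i\ge t$, and by the coordinate sum if $i<t$.
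\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:dense}}

We first derive the main theorem from Theorem~\ref{thm:dense}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=|G|$ and assume $\eps\le1$. Suppose first that $n\ge2k$, and embed the trees in decreasing order. After $T_k,\dots,T_{i+1}$ are packed, at least $kn/2-(k-i)k\ge in/2$ edges remain. These contain $T_i$ by Theorem~\ref{thm:ES}.

Suppose now that $n<2k$. Then $d:=\delta(G)\ge(\frac12+\frac\eps2)n$. Give $T_i$ the new index $\lceil in/d\rceil$. These indices are distinct and at most $(1-\eps/3)n$. Fill the missing indices with one-vertex trees, and apply Theorem~\ref{thm:dense} with $\eps/3$.
\end{proof}

The rest of this section proves Theorem~\ref{thm:dense}, using a rounding lemma whose proof is postponed to Section~\ref{sec:round}. Its setting is as follows.

A set $V$ of at most $n$ vertices is partitioned into \emph{blocks} of size $b=\lceil n^{0.05}\rceil$. We have a collection $\cT$ of trees, each with at most $n$ vertices. Each $T\in\cT$ is assigned a block $B_T$, and each block is assigned to at most $b$ trees. Each tree comes with some vertex-disjoint subtrees of order at most $K$, its \emph{pieces}. A piece $F$ of $T$ has a root $r_F$, an \emph{anchor} $c_F\in V$ and a random map $\psi_F:V(F)\to V$.

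A \emph{copy} is a pair $(F,\psi)$ with $\PP[\psi_F=\psi]>0$. It \emph{uses} the \emph{places} $(T,\psi(y))$ for $y\in V(F)$, the pairs $\psi(y)\psi(y')$ for $yy'\in E(F)$, and the pair $c_F\psi(r_F)$. Places and unordered pairs of vertices are called \emph{resources}.

\begin{lemma}\label{lem:round}
Suppose $1/n\ll\zeta,\eps,1/K\le1/2$. In the above setting, assume the following.
\begin{enumerate}[label={\rm(A\arabic*)}]
\item\label{A1} For every piece $F$ of a tree $T$, the map $\psi_F$ sends the vertices of $F$ into distinct blocks, none of which equals $B_T$ or contains $c_F$. Any $i$ given vertices of $F$ have given images with probability at most $(K/n)^i$.
\item\label{A2} Each resource is used by at most $1-\eps$ of the copies $(F,\psi_F)$ in expectation.
\item\label{A3} Each vertex is the anchor of at most $3n$ pieces. For distinct blocks $B,B'$, at most $2n^{0.995}$ pieces of trees with $B_T=B$ have their anchor in $B'$.
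\end{enumerate}
Let $\Omega$ be a set of at most $3n$ functions $\omega$ from the copies to $[0,K]$, each satisfying $\bar\omega:=\sum_F\EE\,\omega(F,\psi_F)\le3n$. Then there is a set $\cM$ of copies of distinct pieces, no two using a common resource, such that $\omega(\cM)=\bar\omega\pm\zeta n$ for all $\omega\in\Omega$.
\end{lemma}

Now let $G$ and $T_1,\dots,T_m$ be as in Theorem~\ref{thm:dense}. Choose constants with
\[
1/n\ll1/K\ll1/\ell\ll\eta\ll1/L\ll\gamma\ll\eps\le1/2,
\]
and let $b=\lceil n^{0.05}\rceil$.

\step{Step 1. Partitioning $G$.}
Let $P$ be the transition matrix of the simple random walk on $G$, and put $P_i=P^{\min\{i,L\}}$. Let $\sigma(v)=d_G(v)/d\in[1,2]$, so that $\sum_u\sigma(u)P(u,v)=\sigma(v)$.

For $i\ge1$ the entries of $P^i$ are at most $1/d\le2/n$. Any two vertices have at least $2\eps n$ common neighbours, so for $i\ge2$ the entries are at least $2\eps/n$. In particular, two further steps of the walk shrink total variation distance by a factor $1-2\eps$. Thus two entries in a column of $P^L$ differ by at most $(1-2\eps)^{\lfloor(L-1)/2\rfloor}\cdot2/n$, and so
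\begin{equation}\label{eq:mix}
P^L(u',v)\le(1+\gamma/3)P^L(u,v)\quad\text{for all }u,u',v.
\end{equation}

Partition $V(G)$ at random into a set $R$ with $\gamma n\le|R|<\gamma n+b$ and blocks of size $b$. Let $V=V(G)\setminus R$ and $N=|V|$. Apply Hoeffding's inequality to $R$ and to each block. It shows that we can fix a partition such that, for all $u,v\in V(G)$, all $i\in[L]$ and every union $U$ of blocks,
\begin{enumerate}[label={\rm(Q\arabic*)}]
\item\label{Q1} $u$ and $v$ have at least $\eps\gamma n$ common neighbours in $R$,
\item\label{Q2} $d_G(u,U)\ge(1-\eta)d_G(u)|U|/n$,
\item\label{Q3} $\sum_{u'\in U}P^i(u,u')P(u',v)\le(1+\eta)P^{i+1}(u,v)|U|/n$,
\item\label{Q4} $\sum_{u'\in U}\sigma(u')P^i(u',v)\le(1+\eta)\sigma(v)|U|/n$.
\end{enumerate}

A \emph{step from $u$ into $U$} is the choice of a uniformly random neighbour of $u$ in $U$ outside some forbidden set of size at most $\eta|U|/2$. The forbidden set may depend on the past. By \ref{Q2}, given the past, such a step chooses $v$ with probability at most
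\begin{equation}\label{eq:step}
(1+3\eta)\frac n{|U|}P(u,v).
\end{equation}
The next claim shows that these errors do not accumulate.

\begin{claim}\label{cl:walk}
Fix a vertex $v_0$ and unions of blocks $U_1,U_2,\dots$. Consider a random process, which may halt, in which each $v_i$ is obtained by a step from $v_{i-1}$ into $U_i$. Then for all $i\ge1$ and $v\in U_i$,
\[
\PP[v_i=v]\le(1+\gamma)\frac n{|U_i|}P_i(v_0,v).
\]
\end{claim}

\begin{proof}
For $i\le L$, induction using \eqref{eq:step} and \ref{Q3} gives the bound with $(1+5\eta)^i$ in place of $1+\gamma$. For $i>L$, condition on the process up to the choice of $v_{i-L}$. Then apply the case $i=L$ and \eqref{eq:mix}.
\end{proof}

\step{Step 2. Cutting the trees.}
Let $T$ be one of the trees, and define three sets of vertices.
\begin{itemize}
\item $A_1$ consists of an arbitrary vertex $x_0$ and all vertices of degree at least $n/K$.
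\item $A_2$ consists of $A_1$ and all vertices of degree at least $n^{0.99}$.
\item $A_3$ consists of $A_2$, all vertices of degree more than $K$, and at most $n/K$ vertices whose removal leaves components of order at most $K$.
\end{itemize}
The last of these are found by repeatedly cutting off a minimal rooted subtree with more than $K$ vertices and taking its root. Lemma~\ref{lem:cut} gives sets $Z,S_1,S_2,S_3$ with
\[
|Z|\le3n/\ell,\qquad|S_1|\le7\ell K,\qquad|S_2|\le n^{0.02},\qquad|S_3|\le n/\ell.
\]
The vertices of $S_3$ are the \emph{hubs}. A hub is \emph{large} if it lies in $S_2$, and \emph{small} otherwise.

The \emph{pieces} of $T$ are the components of $T-Z-S_3$. A piece $F$ has at most $K$ vertices, each of degree at most $K$ in $T$. By \ref{S2}, exactly one edge $x_Fr_F$ joins a hub $x_F$ to a vertex $r_F$ of $F$. We take $r_F$ as the root of $F$. Let $a(T)$ be the number of pieces and $f(T)$ the number of edges inside them. The pieces have $a(T)+f(T)\le e(T)$ vertices in total.

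For each component of $T[S_3]$ not containing $x_0$, add an edge from $x_0$ to one of its vertices, chosen in $S_j$ with $j$ minimal. This turns $T[S_3]$ into a tree $S$, the \emph{skeleton}, which we root at $x_0$. By \ref{S2}, both $S_1$ and $S_2$ induce subtrees of $S$ containing $x_0$. We shall embed the added edges too, and discard them at the end.

For $x\notin Z$ let $z(x)$ be the number of neighbours of $x$ in $Z$. By \ref{S3}, these numbers sum to at most $2|Z|$. The \emph{weight} of a hub $x$ is
\[
w(x)=|\{F:x_F=x\}|+\eta^{-2}\big(d_S(x)+z(x)\big).
\]
Then
\begin{equation}\label{eq:w}
w(S_3)\le a(T)+\gamma n,\qquad w(x)\le n/\sqrt K\ \text{ if }x\notin S_1,\qquad w(x)\le n^{0.995}\ \text{ if }x\notin S_2.
\end{equation}

\step{Step 3. Assigning blocks to trees.}
Round each of $w(S_2)$, $w(S_3\setminus S_2)$ and $f(T)$ up to a positive multiple of $\gamma n$. The resulting triple is the \emph{class} of $T$. Let the classes that occur be $(\lambda_j,\lambda'_j,f_j)$ for $j\in[r]$, so $r\le2\gamma^{-3}$. Put $a_j=\lambda_j+\lambda'_j+10\gamma n$. For $T$ in class $j$,
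\begin{equation}\label{eq:class}
a(T)+f(T)\le a_j+f_j\le e(T)+14\gamma n.
\end{equation}

Label the vertices of $S_1$ by $1,\dots,|S_1|$, with $x_0$ first. For a label $q$ and $0\le i\le L$, consider the large hubs whose nearest vertex of $S_1$ in $S$ has label $q$ and lies at distance $i$ (at least $L$, if $i=L$). Let $w(q,i)$ be their total weight, rounded up to a multiple of $n/K^2$. Then
\begin{equation}\label{eq:type}
\sum_{q,i}w(q,i)\le\lambda_j+\gamma n.
\end{equation}
The \emph{type} of $T$ consists of its class, the labelled tree $S[S_1]$ and the numbers $w(q,i)$. The number of types is bounded in terms of $K$.

Add at most $3\gamma n$ duplicates of our trees, so that each class has at least $\gamma^4n$ trees and the number of trees of each type is divisible by $b$. Call the new collection $\cT$. Split it into \emph{batches} of $b$ trees of the same type. Give each batch its own block, and write $B_T$ for the block of the batch containing $T$. Let $C_j$ be the union of the blocks given to class $j$, and let $C_0$ be the union of the unused blocks. Put $n_j=|C_j|$. Then every $n_j$ is at least $\gamma^4n$, and for $j\ge1$ it is the number of trees in class $j$.

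Put $\theta_0=s_0=0$, and for $j\in[r]$ put
\[
\theta_j=\frac{a_j}{a_j+f_j},\qquad s_j=\Big(1+\frac\eps2\Big)\frac nd(a_j+f_j).
\]
List $\cT$ in non-increasing order of size. The $t$th tree has at most $(m+1-t+3\gamma n)d/n$ edges. If it is in class $j$, then \eqref{eq:class} gives
\[
\frac nd(a_j+f_j)\le m+1-t+31\gamma n\le N-t-\frac{\eps n}2,
\]
and so $s_j\le N-t$. Let $I_j$ be the set of positions of the trees of class $j$, and let $I_0$ be the rest of $[N]$. Lemma~\ref{lem:plan} gives distributions $p_j$ with marginals $\mu_j$ satisfying \eqref{T1} and \eqref{T2}.

\step{Step 4. Packing the skeletons.}
For a vertex $y$ of a piece $F$, let $i(y)\ge1$ be its distance from $x_F$ in the tree. Given a map $\phi$ from the hubs to $V$, define for $j\in[r]$ and $u\in V$
\[
Y_j(u)=\sum_F\sum_{yy'}P_{i(y)}(\phi(x_F),u).
\]
Here $F$ ranges over the pieces of all trees of class $j$, and $yy'$ ranges over the edges of $F$, with $y$ the parent of $y'$. This quantity will control the use of the edges at $u$.

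\begin{claim}\label{cl:skel}
There is a packing $\phi$ of the skeletons into $G$ satisfying the following for all $j\in[r]$.
\begin{enumerate}[label={\rm($\Phi$\arabic*)}]
\item\label{P1} The hubs of each tree $T$ of class $j$ are mapped into $C_j$. A hub is mapped into $B_T$ if and only if it is large.
\item\label{P2} The hubs mapped to any $v\in C_j$ have total weight at most $a_j\sigma(v)\le3n$.
\item\label{P3} The small hubs of any one batch that are mapped into any one block have total weight at most $2n^{0.995}$.
\item\label{P4} $Y_j(u)\le(1+4\gamma)n_jf_j\sigma(u)/n$ for all $u\in V$.
\end{enumerate}
\end{claim}

\begin{proof}
We treat the batches one at a time. A small hub will never be put in the same block as its parent. Hence, when we reach a batch of class $j$ with block $B$, all edges of $G[B]$ are unused. We embed its skeletons in three stages.

\smallskip\emph{Stage 1: the sets $S_1$.}
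All trees of the batch have the same labelled tree $S[S_1]$. We find $b$ edge-disjoint copies of it in $G[B]$ such that each label takes each value in $B$ exactly once. Start with one copy of $x_0$ at every vertex, and add one leaf at a time.

To add a leaf with parent $q$, form a digraph on $B$. It has an arc from $u$ to $v$ if $uv$ is an unused edge and $v$ is not in the copy that has $q$ at $u$. By \ref{Q2}, all in- and outdegrees are at least $(\frac12+\frac\eps2)b-3|S_1|\ge b/2$. So there is a directed Hamilton cycle, and its arcs extend all the copies as required.

Finally, assign the $b$ copies to the $b$ trees by a uniformly random bijection.

\smallskip\emph{Stage 2: the other large hubs.}
Take the trees in turn, and embed the vertices of $S_2\setminus S_1$ with parents before children. Each is embedded by a step into $B$ from the image of its parent. Call $v\in B$ \emph{full} if the large hubs already at $v$ have weight more than $(\lambda_j+5\gamma n)\sigma(v)$. We abort if more than $\eta^2b$ vertices become full. In a step we forbid
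\begin{itemize}
\item the full vertices and the vertices already used by the current tree,
\item the vertices at which the degrees in $S[S_2]$ of the large hubs already placed there sum to more than $n^{0.04}$,
\item the vertices joined to the image of the parent by a used edge.
\end{itemize}
There are at most $2bn^{-0.02}$ vertices of the second kind. Since they are forbidden, there are at most $2n^{0.04}$ of the third kind. So at most $\eta b/2$ vertices are forbidden in all.

To bound the probability of aborting, fix the outcome of Stage 1 and a vertex $v\in B$. Let $X_T$ be the weight that $T$ puts on $v$ in Stage 2, so $X_T\le n/\sqrt K$ by \eqref{eq:w}. Let $u_{T,q}$ be the image of label $q$ in $T$. By Claim~\ref{cl:walk}, the expectation of $X_T$ given the earlier trees is at most
\[
(1+\gamma)\frac nb\sum_q\sum_{i=1}^Lw(q,i)P^i(u_{T,q},v).
\]
For each $q$, the vertices $u_{T,q}$ run through $B$ as $T$ runs through the batch. Stage 1 puts weight at most $\sum_qw(q,0)$ on $v$. By \ref{Q4} and \eqref{eq:type}, this weight and the conditional expectations sum to at most
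\[
(1+2\gamma)(\lambda_j+\gamma n)\sigma(v)\le(\lambda_j+4\gamma n)\sigma(v).
\]
By Lemma~\ref{lem:free}, $v$ becomes full with probability at most $\exp(-\gamma^2\sqrt K/8)\le\eta^3$. By Markov's inequality we abort with probability at most $\eta$. We run Stages 1 and 2 conditioned on not aborting. The large hubs at $v$ then have weight at most $(\lambda_j+6\gamma n)\sigma(v)$.

\smallskip\emph{Stage 3: the small hubs.}
Again take the trees in turn, with parents before children, now using steps into $C_j$. We forbid
\begin{itemize}
\item the vertices already used by the current tree,
\item the vertices joined to the image of the parent by a used edge,
\item the block $B$ and the block containing the image of the parent,
\item every block in which the small hubs of this batch already have weight more than $n^{0.995}$.
\end{itemize}
The last rule and \eqref{eq:w} give \ref{P3}. A batch has total weight at most $2nb$, so that rule forbids at most $2b^2n^{0.005}$ vertices.

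We halt the entire process if, after some batch, the small hubs at a vertex $v\in C_j$ have weight more than $(\lambda'_j+4\gamma n)\sigma(v)$. Until then every vertex carries weight at most $3n$. By the definition of $w$, it then lies in at most $3\eta^2n$ used edges. So at most $4\eta^2n\le\eta n_j/2$ vertices are forbidden in each step.

\smallskip\emph{Analysis.}
Condition on the earlier batches. Let $x$ be a hub in the current batch, and let $U=B$ if $x$ is large and $U=C_j$ otherwise. We claim that
\begin{equation}\label{eq:marg}
\PP[\phi(x)=v]\le(1+2\gamma)\sigma(v)/|U|\quad\text{for all }v\in U.
\end{equation}
If $x\in S_1$, its image is uniform in $B$ before we condition on not aborting. Otherwise, apply Claim~\ref{cl:walk} to the path to $x$ from its nearest vertex of $S_1$, and average over the image of that vertex using \ref{Q4}. In both cases the conditioning costs a factor of at most $1/(1-\eta)$, and \eqref{eq:marg} follows.

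By \eqref{eq:marg} and \ref{P3}, each of the $n_j/b$ batches of class $j$ adds at most $2n^{0.995}$ to the weight of the small hubs at $v\in C_j$. It adds at most $(1+2\gamma)b\lambda'_j\sigma(v)/n_j$ in conditional expectation. Lemma~\ref{lem:free} with $t=\gamma n$ and a union bound show that with high probability we never halt. In that case \ref{P1} and \ref{P2} hold.

By \eqref{eq:marg} and \ref{Q4}, we have $\EE P_i(\phi(x),u)\le(1+3\gamma)\sigma(u)/n$ for all $i\ge1$. So each batch of class $j$ adds at most $(1+3\gamma)bf_j\sigma(u)/n$ to $Y_j(u)$ in conditional expectation, and it always adds at most $2b$. Lemma~\ref{lem:free} with $t=\gamma n_jf_j/n\ge\gamma^6n$ shows that \ref{P4} also holds with high probability.
\end{proof}

\step{Step 5. Packing most of the pieces.}
Fix $\phi$ as in Claim~\ref{cl:skel}. Let $F$ be a piece of a tree $T$ of class $j$, and let its anchor be $c_F=\phi(x_F)$. We define $\psi_F$ in two rounds.

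First choose a random map $\chi:V(F)\to\{0,\dots,r\}$. The value $\chi(r_F)$ has law $\mu_j$, and a child of a vertex with value $\alpha$ gets the value $\beta$ with probability $p_j(\alpha,\beta)/\mu_j(\alpha)$. As $p_j$ is symmetric, every vertex has law $\mu_j$ and every edge has law $p_j$.

Then, with parents before children, choose $\psi_F(y)$ by a step into $C_{\chi(y)}$ from the image of its parent, or from $c_F$ if $y=r_F$. We forbid the images of the hubs of $T$ and the vertices reached along an edge used by a skeleton. We also forbid $B_T$ and the blocks containing $c_F$ or an earlier vertex of $\psi_F(F)$. This is at most $5\eta^2n$ vertices, as permitted.

By \eqref{eq:step}, each step takes a given value with conditional probability at most $3\gamma^{-4}/n$. So \ref{A1} holds. Condition \ref{A3} follows from \ref{P1}--\ref{P3}. We now verify \ref{A2} with $\eps/4$ in place of $\eps$. Let $u\in C_\alpha$ and $v\in C_\beta$.

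\smallskip\emph{Places.} By Claim~\ref{cl:walk}, a vertex in a piece of a tree $T$ of class $j$ is mapped to $v$ with probability at most $(1+\gamma)\mu_j(\beta)n/(n_\beta d)$. By \eqref{eq:class} and \eqref{T1}, the expected use of $(T,v)$ is at most
\[
\frac{1+\gamma}{1+\eps/2}\cdot\frac{s_j\mu_j(\beta)}{n_\beta}\le1-\frac\eps4.
\]

\emph{Edges from anchors.} Let $uv\in E(G)$. By \ref{P1} and \ref{P2}, at most $a_\alpha\sigma(u)$ pieces have anchor $u$, and all of them come from class $\alpha$. (There are none if $\alpha=0$.) The expected number whose root is mapped to $v$ is at most
\begin{equation}\label{eq:load1}
a_\alpha\sigma(u)\cdot(1+\gamma)\frac{\mu_\alpha(\beta)n}{n_\beta d_G(u)}=\frac{1+\gamma}{1+\eps/2}\cdot\frac{n_\alpha\theta_\alpha s_\alpha\mu_\alpha(\beta)}{n_\alpha n_\beta}.
\end{equation}

\emph{Edges inside pieces.} Let $y$ be the parent of $y'$ in a piece $F$ of class $j$. By Claim~\ref{cl:walk} and \eqref{eq:step},
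\[
\PP[\psi_F(y)=u,\ \psi_F(y')=v]\le(1+2\gamma)p_j(\alpha,\beta)\frac{n^2}{n_\alpha n_\beta}\cdot\frac{P_{i(y)}(c_F,u)}{d_G(u)}.
\]
By \ref{P4}, the sum of this over all such edges in class $j$ is at most
\begin{equation}\label{eq:load2}
(1+7\gamma)\frac nd\cdot\frac{n_jf_jp_j(\alpha,\beta)}{n_\alpha n_\beta}=\frac{1+7\gamma}{1+\eps/2}\cdot\frac{n_j(1-\theta_j)s_jp_j(\alpha,\beta)}{n_\alpha n_\beta}.
\end{equation}
Add \eqref{eq:load1} and \eqref{eq:load2} over all $j$ and both orders of $u,v$. By \eqref{T2}, the expected use of $uv$ is at most $(1+7\gamma)/(1+\eps/2)\le1-\eps/4$. Non-edges are never used, so \ref{A2} holds.

\smallskip
We apply Lemma~\ref{lem:round} with $\zeta=\eta^2$ and the following functions of a copy $(F,\psi)$.
\begin{itemize}
\item For each $T\in\cT$, the function that equals $|F|$ if $F$ is a piece of $T$, and $0$ otherwise.
\item For each $v\in V$, the indicator of $c_F=v$.
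\item For each $v\in V$, the sum of $z(y)$ over the vertices $y$ of $F$ with $\psi(y)=v$.
\end{itemize}
For a function of the third kind, $\bar\omega\le n\cdot(6n/\ell)\cdot3\gamma^{-4}/n\le\eta^2n$. The copies given by the lemma extend $\phi$ to injective, edge-disjoint partial embeddings of the trees into $G[V]$, with the following properties.
\begin{enumerate}[label={\rm(M\arabic*)}]
\item\label{M1} The unembedded pieces of each tree have at most $\eta^2n$ vertices in total.
\item\label{M2} Each $v\in V$ is the anchor of at most $\eta^2n$ unembedded pieces.
\item\label{M3} For each $v\in V$, the sum of $z(y)$ over the vertices $y$ of pieces embedded at $v$ is at most $2\eta^2n$.
\end{enumerate}

\step{Step 6. Completing the packing in $R$.}
By \ref{M1}, each tree has at most $2\eta^2n$ unembedded vertices. Each of them has degree less than $n/K$. List the vertices of the unembedded pieces first, with parents before children, and then $Z$ in the order of \ref{S3}. Each listed vertex has at most two neighbours that are embedded or earlier. So the degrees of the listed vertices of all trees sum to at most $8\eta^2n^2$. By \ref{P2}, \ref{M2} and \ref{M3}, each $v\in V$ needs at most $6\eta^2n$ further edges.

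We embed the listed vertices greedily into $R$, whose incident edges are all unused. Call a vertex of $R$ \emph{busy} if the degrees of the tree vertices placed on it sum to more than $\eta n$. There are never more than $8\eta n$ busy vertices. As long as we avoid them, every vertex of $G$ lies in at most $2\eta n$ used edges meeting $R$.

By \ref{Q1}, the next vertex has at least $\eps\gamma n$ candidates in $R$ adjacent to the images of its embedded neighbours. At most $8\eta n+2\eta^2n+4\eta n<\eps\gamma n$ of them are busy, are already used by the same tree, or require a used edge. So we can always continue, and $\cT$ packs into $G$. This proves Theorem~\ref{thm:dense}.\qed

\section{Proof of Lemma \ref{lem:round}}\label{sec:round}

Write $p(F,\psi)=\PP[\psi_F=\psi]$, and say that the copy $(F,\psi)$ also uses the piece $F$. Implicit constants depend only on $K$ and $\eps$. We call $c_F\psi(r_F)$ the \emph{anchor pair} of the copy and $(T,\psi(r_F))$ its \emph{root place}.

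We cannot apply Corollary~\ref{cor:EGJ} directly. If $T$ is a star with centre at $c$, then every copy that uses the place $(T,v)$ also uses the pair $cv$. We shall first decide at random which such couples of resources are to be used together.

\step{Step 1. Cells and tokens.}
For distinct blocks $B,B'$, the \emph{cell} $\{B,B'\}$ consists of the pairs $uv$ with $u\in B$ and $v\in B'$, and the places $(T,v)$ such that $B_T$ is one of the two blocks and $v$ lies in the other. A cell contains at most $3b^2$ resources.

A \emph{link} consists of a place $(T,v)$ with $v\notin B_T$ and a pair $cv$ with $c\in B_T$. Its two resources lie in the same cell, and each resource lies in at most $2b$ links. A \emph{token} is a link or a single resource in some cell.

We partition the resources of a copy $(F,\psi)$ into its \emph{tokens}. If $c_F\in B_T$, the anchor pair and the root place form one token, a link. All other resources form tokens on their own. By \ref{A1}, a copy has at most $2K$ tokens and they lie in distinct cells.

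The next claim says that different cells interact weakly.

\begin{claim}\label{cl:cell}
Let $x$ be a piece or a resource, and let $Q$ be a cell not containing $x$. Consider the copies that use both $x$ and a resource in $Q$. Call such a copy \emph{special} if these two are its anchor pair and its root place, in either order. Then special copies have no link and have total $p$-weight $O(n^{-0.005})$. The other copies have total $p$-weight $O(b/n)$.
\end{claim}

\begin{proof}
Let $W$ be the union of the two blocks of $Q$. Each resource of a copy \emph{involves} one or two vertices of the piece, namely those whose images define it. If the resource is in $Q$, these images lie in $W$. So if $x$ is a piece, then \ref{A1} gives the bound $O(b/n)$.

Let $x$ be a resource. By \ref{A3}, there are $O(n)$ choices of a piece and a vertex through which $x$ can be used as a place or as an anchor pair. There are $O(n^2)$ choices of a piece and an ordered edge that can be mapped to $x$. By \ref{A1}, each choice of the first kind occurs with probability $O(1/n)$, and each of the second with probability $O(1/n^2)$. If the resource in $Q$ involves a further vertex, that vertex is mapped into $W$, and we gain a factor $O(b/n)$. So we may assume that it involves no further vertex.

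Suppose that $x$ is the image of an edge of the piece. Then the resource in $Q$ is a place or the anchor pair, so $B_T\subseteq W$ or $c_F\in W$. By \ref{A3} this leaves $O(bn)$ choices, of total weight $O(b/n)$.

Otherwise the two resources are the anchor pair and the root place, so the copy is special. They lie in different cells, so $c_F\notin B_T$ and the copy has no link. Moreover, $x$ and $Q$ leave $O(1)$ possibilities for the image of the root, the block $B_T$ and the block containing $c_F$. By \ref{A3} there are $O(n^{0.995})$ possible pieces, and each contributes $O(1/n)$.
\end{proof}

\step{Step 2. Opening tokens at random.}
For a token $\tau$, let $\lambda(\tau)$ be the total $p$-weight of the copies having $\tau$ as a token. The links of a cell form a bipartite graph between its places and its pairs. Give each link $\tau$ the value $\lambda(\tau)+\eps/(4b)$. By \ref{A2}, the values at a resource $x$ sum to at most $1-\lambda(x)-\eps/2$.

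A fractional matching in a bipartite graph is a convex combination of matchings. So there is a random matching that contains each link with probability equal to its value. Choose these matchings independently for different cells. A link is \emph{open} if it is in the matching, and a single resource is \emph{open} if it is unmatched. Distinct open tokens share no resource. The probability $\pi(\tau)$ that $\tau$ is open satisfies $\pi(\tau)\ge\lambda(\tau)$. It is at least $\eps/2$ for a single resource, and at least $\eps/(4b)$ for a link.

For a copy $e$, put $\hat p(e)=p(e)/\prod_\tau\pi(\tau)$, where the product is over the tokens of $e$. Let $p'(e)=\hat p(e)$ if all these tokens are open, and $p'(e)=0$ otherwise. Then $\EE p'(e)=p(e)$. Also $\hat p(e)=O(p(e))$ if $e$ has no link, and $\hat p(e)=O(bp(e))$ always.

\step{Step 3. Concentration.}
For a token $\tau$, let $D(\tau)$ be the total $\hat p$-weight of the copies that have $\tau$ as a token and have all their other tokens open. For a piece $F$, let $D(F)$ be the total $p'$-weight of its copies. Then $\EE D(\tau)=\lambda(\tau)/\pi(\tau)\le1$ and $\EE D(F)=1$.

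Fix one of these variables, and let $x$ be the piece or a resource of the token. The variable does not depend on the cell containing $x$, if there is one. Any other cell $Q$ changes it by at most $c'_Q+c''_Q$, where $c'_Q$ and $c''_Q$ are the $\hat p$-weights of the special and the other copies in Claim~\ref{cl:cell}. The copies using $x$ have $p$-weight at most $1$, and each meets at most $2K$ cells. Therefore
\[
\max_Qc'_Q=O(n^{-0.005}),\quad\sum_Qc'_Q=O(1),\quad\max_Qc''_Q=O(b^2/n),\quad\sum_Qc''_Q=O(b).
\]
Hence $\sum_Q(c'_Q+c''_Q)^2=O(n^{-0.005})$. By McDiarmid's inequality and a union bound, with high probability all the variables $D(\tau)$ and $D(F)$ are at most $1+n^{-0.001}$.

Next let $\omega\in\Omega$, and consider $\sum_ep'(e)\omega(e)$, whose expectation is $\bar\omega$. A cell $Q$ has $O(b^2)$ resources, so it changes this sum by at most some $c_Q=O(b^3)$. We may take $\sum_Qc_Q\le2K\sum_e\hat p(e)\omega(e)=O(bn)$, so that $\sum_Qc_Q^2=O(b^4n)=O(n^{1.2})$. Thus with high probability $\sum_ep'(e)\omega(e)=\bar\omega\pm n^{0.9}$ for all $\omega\in\Omega$. Fix an outcome with both properties.

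\step{Step 4. Choosing the copies.}
Let $\cH$ be the hypergraph whose vertices are the pieces and the open tokens. It has one edge for each copy $e$ with $p'(e)>0$, consisting of the piece and the tokens of $e$. There are at most $n^{K+2}$ edges, each of size at most $2K+1$.

By Step 3, the edges at each vertex have $p'$-weight at most $1+n^{-0.001}$. No edge contains two pieces, or two tokens from the same cell. By Claim~\ref{cl:cell}, the edges containing any other two vertices have $p'$-weight $O(n^{-0.005}+b^2/n)\le n^{-0.001}$.

Apply Corollary~\ref{cor:EGJ} with $p'$, $3K$, $0.001$ and $\zeta/2$ in place of $p$, $r$, $\alpha$ and $\zeta$. We obtain a matching $\cM$ with $\omega(\cM)=\bar\omega\pm\zeta n$ for all $\omega\in\Omega$. Its copies have distinct pieces and no common token. Since distinct open tokens share no resource, they use no common resource. This proves Lemma~\ref{lem:round}.\qed

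\end{document}
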